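# The limiting eigenvalue distributions of arbitrary polynomials in heavy Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The joint $*$-distribution of independent heavy Wigner matrices gives the limiting spectrum of their Hermitian polynomials. It does not by itself control the eigenvalues of non-normal ones. We prove that the empirical eigenvalue distribution of every $*$-polynomial in independent sparse networks and stable Lévy matrices converges to the Brown measure of its limit. The mean degrees and the stability indices are arbitrary. The matrices may be real or complex, and either Hermitian or with independent entries. The weights of the networks need only a moment of some positive order and a law which is not singular. The result follows from a theorem in which all the entries outside a small proportion of rows and columns are arbitrary. The main tool is a deterministic delocalization theorem for approximate eigenvectors at most values of the spectral parameter.

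**Keywords:** Brown measure, heavy Wigner matrices, Lévy matrices, Erdős–Rényi graphs, non-normal matrices.

## 1 Introduction

### 1.1 Motivations

Let $\mathbf X_N=(X_1,\dots,X_p)$ be independent random $N\times N$ matrices and let $P$ be a non commutative $*$-polynomial. We look for the limit of the **empirical eigenvalue distribution**
$$\mathcal L_{P(\mathbf X_N)}=\frac1N\sum_{i=1}^N\delta_{\lambda_i},$$
where $\lambda_1,\dots,\lambda_N$ are the eigenvalues of $P(\mathbf X_N)$.

A **heavy Wigner matrix** is a Hermitian matrix with independent entries whose even moments may all be of order $1/N$. The model is due to Ryan [14] and Zakharevich [17]. Its main examples come from weighted random graphs of bounded mean degree [12] and from matrices with entries of infinite variance [2]. Independent heavy Wigner matrices are in general not asymptotically free. Male [13] described their joint limit by sums over trees and obtained the convergence of $\mathcal L_{P(\mathbf X_N)}$ for Hermitian polynomials, including polynomials in Lévy matrices.

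For a general polynomial, the candidate limit is the following measure.

**Definition 1.1 (Brown measure).** Let $\nu_{N,z}$ be the empirical distribution of the singular values of $P(\mathbf X_N)-z$. Suppose that for every $z\in\mathbb C$ it converges weakly in probability to a deterministic measure $\nu_z$. The Brown measure of the limit is
$$\mu_P=\frac1{2\pi}\Delta U,\qquad U(z)=\int\log t\,d\nu_z(t).$$

When $\nu_z$ is the distribution of $|a-z|$, for an operator $a$ affiliated with a finite von Neumann algebra, this is the usual Brown measure of $a$ [8].

**The convergence of singular values does not imply the convergence of eigenvalues.** The nilpotent Jordan block has all its eigenvalues at zero, while the Brown measure of its limit is uniform on the unit circle. A single exponentially small singular value causes the discrepancy. Excluding such singular values is the main difficulty of the subject.

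For light tails, convergence to $\mu_P$ was conjectured by Belinschi, Śniady and Speicher [1]. Cook, Guionnet and Husson [7] proved it for quadratic polynomials in Ginibre matrices without adjoints, and Han [9] for any degree. Collins, Kitagawa, Miyagawa, Yuan and Zhong [6] treated all polynomials in GUE matrices. Han [10] treated Wigner matrices with bounded densities and $2+\varepsilon$ moments. In all these cases the limit is a polynomial in free semicircular variables.

For heavy matrices, the results in the literature concern particular ensembles. Bordenave, Caputo and Chafaï [4] treated one matrix with independent heavy-tailed entries, and Campbell and O'Rourke [5] its elliptic version. In bounded degree, Sah, Sahasrabudhe and Sawhney [15] treated one directed Erdős–Rényi graph, and He and Huang [11] one regular digraph.

In this article we treat **all polynomials, in bounded degree and in infinite variance**. No quantitative regularity of $\nu_z$ is available at this level of generality, and the proof uses none. In particular it applies at percolation thresholds.

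### 1.2 Examples of models

Each matrix has entries in $\mathbb K=\mathbb R$ or $\mathbb C$, and is either Hermitian or without symmetry. These two choices form its *symmetry class*. Its *free entries* are those on and above the diagonal in the Hermitian case, and all the entries otherwise. In both models below the free entries are independent.

**Networks.** Fix $d>0$ and a random weight $w\in\mathbb K$. Its law is invariant under complex conjugation, and $\mathbb E|w|^\gamma<\infty$ for some $\gamma>0$. The diagonal of the matrix is zero. Each off-diagonal free entry is a copy of $w$ with probability $d/N$, and is left empty (equal to zero) otherwise. The network is *non-singular* if the law of $w$ is not singular with respect to Lebesgue measure on $\mathbb K$. The absolutely continuous part may have arbitrarily small mass.

**Stable Lévy matrices.** Fix $\alpha\in(0,2)$. The free entries are copies of $N^{-1/\alpha}y$, where $y\in\mathbb K$ has characteristic function $\exp(-|\xi|^\alpha)$. On the diagonal of a Hermitian matrix we take real parts.

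## 2 Statement of the main results

### 2.1 The limiting eigenvalue distribution of polynomials in heavy matrices

**Theorem 2.1 (Convergence to the Brown measure).** *Let $X_1,\dots,X_p$ be independent, each a non-singular network or a stable Lévy matrix. Their parameters and symmetry classes may differ. For every $*$-polynomial $P$, the measures $\nu_z$ exist, $\mu_P$ is a probability measure, and*
$$\mathcal L_{P(\mathbf X_N)}\longrightarrow\mu_P\qquad\text{weakly in probability.}$$
*Moreover, for every compact set $\mathcal K\subset\mathbb C$,*
$$\mathbb E\int_{\mathcal K}\Big|\frac1N\log|\det(P(\mathbf X_N)-z)|-U(z)\Big|\,dz\longrightarrow0 .$$

Here and below, $dz$ is Lebesgue measure on $\mathbb C$.

### 2.2 Matrices with an arbitrary block

Theorem 2.1 is deduced from a more general statement. We call the elements of $[N]=\{1,\dots,N\}$ *sites*. Fix $\kappa\in(0,1)$ and a deterministic set $W$ of at least $\kappa N$ sites. An entry is *outer* if its row or column index is in $W$.

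Let $X_1,\dots,X_p$ be random matrices, each in a fixed symmetry class. We suppose that the outer free entries are independent, and independent of the collection of all entries indexed by $W^c\times W^c$. The constants in the next three assumptions do not depend on $N$.

**Assumption 1 (Growth).** For some $\gamma\in(0,1]$, one has $\mathbb E\sum_j\operatorname{Tr}|X_j|^\gamma=O(N)$.

**Assumption 2 (Diffuse component).** Call a probability measure on $\mathbb K$ *diffuse* if it has bounded density and bounded support. For each $j$ there is a diffuse measure $\pi_j$ such that every off-diagonal outer free entry of $X_j$ has law at least $\frac\kappa N\pi_j$.

**Assumption 3 (Removable rows).** For every $q$ there is $C_q$ with the following property. Let $m\in W$. Let $f$ be a complex polynomial of degree at most $q$ in the real and imaginary parts of the entries in row and column $m$ of the matrices, with $f(0)=1$. Then $\mathbb E\log^-|f|\le C_q$.

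Apart from Assumption 1, **the blocks indexed by $W^c$ are arbitrary**. We list singular values in increasing order, $\sigma_1\le\sigma_2\le\cdots$.

**Theorem 2.2 (Small singular values are negligible).** *Under the three assumptions, for every $*$-polynomial $P$ and every compact $\mathcal K\subset\mathbb C$,*
$$\lim_{\eta\to0}\ \limsup_{N\to\infty}\ \mathbb E\int_{\mathcal K}\frac1N\sum_{i=1}^N\log^+\frac{\eta}{\sigma_i(P(\mathbf X_N)-z)}\,dz=0. \tag{2.1}$$
*If the limits $\nu_z$ exist, the conclusions of Theorem 2.1 hold.*

The proof has three parts. Section 3 replaces $P-z$ by a linear pencil. Section 4 shows that for arbitrary matrices and most $z$, approximate null vectors of this pencil spread over many sites. Section 5 removes short paths whose ends have high degree and then restores them. Because of the spreading, restoring a path is likely to eliminate a small singular value.

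Two ideas are borrowed. The reduction to irreducible pencils and the doubled algebra of Lemma 3.1(iii) appear in Han's papers [9, 10]. Exposing vertices of high degree last, while following products of singular values, is the strategy of [15]. The graph expansion arguments used there are replaced here by the deterministic Theorem 4.1.

### 2.3 Application to Erdős–Rényi graphs

Theorem 2.1 does not cover purely atomic weights, nor all laws in the domain of attraction of a stable law. In particular, we do not prove it for unweighted adjacency matrices. For these, adding $o(N)$ random entries is enough. This is a sparse analogue of Śniady's regularization theorem [16].

**Corollary 2.3 (Arbitrary weights).** *Let $\mathbf X_N$ consist of independent networks with arbitrary weights. In each matrix, fill every empty off-diagonal free entry, independently with probability $\varepsilon/(N-d)$, with a uniform variable in the unit ball of $\mathbb K$. Call the result $\mathbf X_N^{\varepsilon}$. For every $P$ there is a sequence $\varepsilon_N\to0$ such that $\mathcal L_{P(\mathbf X_N^{\varepsilon_N})}$ converges weakly in probability to the Brown measure $\mu_P$ of the unperturbed model.*

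## 3 The linearization of the polynomial

We may assume that $P$ is not constant and, by shifting $z$, that $P(0)=0$.

### 3.1 Letters and words

Consider $X_j$, $X_j^T$, $\overline X_j$ and $X_j^*$, and identify those which coincide on the whole symmetry class of $X_j$. This leaves one, two or four matrices for each $j$. We denote all of them by $X_c$, where $c$ runs over a finite set of *letters*, and we define $\bar c$ by $X_{\bar c}=X_c^T$. Thus $P$ is a polynomial $\sum_uP_uu$ in the letters. For a word $u=c_1\cdots c_l$ we put $\bar u=\bar c_l\cdots\bar c_1$.

For distinct sites $m,m'$, the numbers $X_c(m,m')$ are the free entries at $(m,m')$ and $(m',m)$, together with the conjugates of the complex ones. We use them as the variables of polynomials in the real and imaginary parts of these entries.

A *tuple* is any collection $A=(A_c)$ of complex $n\times n$ matrices. It is *symmetric* if $A_{\bar c}=A_c^T$ for all $c$. We put $\Theta(A)=\sum_c\operatorname{Tr}|A_c|^\gamma$.

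### 3.2 The pencil

**Lemma 3.1 (A completely reducible linearization).** *There are an integer $D$, a finite set $\mathcal Z\subset\mathbb C$ containing $0$, rational $D\times D$ matrices $b^\circ_c(z)$ with poles in $\mathcal Z$, and a finite set $\mathcal U$ of words of length at least $2$, with the following property. On every closed disc $\Omega$ disjoint from $\mathcal Z$ there is a continuous map $T:\Omega\to GL_D(\mathbb C)$ such that, with $b_c=Tb_c^\circ T^{-1}$, $b_u=b_{c_1}\cdots b_{c_l}$ and*
$$L(z)=I-\sum_cb_c(z)\otimes A_c,\qquad L^\circ(z)=I-\sum_cb^\circ_c(z)\otimes A_c,$$
*the following hold for $z\in\Omega$.*

*(i) For every tuple, $\det L(z)=\det(I-P(A)/z)$. Moreover, $(P(A)-z)^{-1}$ is a fixed non commutative polynomial in the $A_c$ and the $D^2$ blocks of size $n\times n$ of $L(z)^{-1}$, with coefficients bounded on $\Omega$.*

*(ii) The $b_c(z)$ are block diagonal for a fixed decomposition $\mathbb C^D=\bigoplus_r\mathbb C^{D_r}$. On each summand, either they all vanish, or the $b_u(z)$ with $u\in\mathcal U$ span the full matrix algebra.*

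*(iii) Put $\hat b_u=b_u\oplus b_{\bar u}^T$. Every $h$ in the span of the $\hat b_u(z)$, $u\ne\emptyset$, satisfies*
$$\|h\|\le C\max_{u\in\mathcal U}|\operatorname{Tr}(\hat b_u(z)h)|.$$

*Proof.* Consider vectors $(v_u)$ indexed by the words of length less than $\deg P$. Define a linear map whose components at $\emptyset$ and at $cu$ are
$$v_\emptyset-z^{-1}\sum_{c,u}P_{cu}A_cv_u\qquad\text{and}\qquad v_{cu}-A_cv_u .$$
It has the form $I-\sum_ca_c(z)\otimes A_c$. By the Schur complement formula, its determinant is $\det(I-P(A)/z)$, and the $(\emptyset,\emptyset)$ block of its inverse is $(I-P(A)/z)^{-1}$.

Over the field $\mathbb C(z)$, put the $a_c$ in block triangular form with irreducible diagonal blocks. Let $b_c^\circ$ be the block diagonal parts. The map above is conjugate to $L^\circ-E$, where $E$ is strictly block triangular and linear in $A$. The inverse of $L^\circ-E$ is $\sum_{r<D}((L^\circ)^{-1}E)^r(L^\circ)^{-1}$. This gives (i).

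In characteristic zero, complete reducibility survives extension of scalars. So some $T$, defined over the algebraic closure of $\mathbb C(z)$, splits $(b_c^\circ)$ into irreducible summands.

The map $u\mapsto\hat b_u$ is multiplicative and completely reducible. The unital algebra it generates is therefore a product of matrix algebras. On it, $\operatorname{Tr}$ is a combination of the traces of the factors with positive integer coefficients. The nonempty words span a two-sided ideal $\mathcal I$, which is a product of some of the factors. Hence the trace form is nondegenerate on $\mathcal I$. Since $\mathcal I=\mathcal I^2$, it has a basis $(\hat b_u)_{u\in\mathcal U}$ of words of length at least $2$. Burnside's theorem gives the alternative in (ii).

These facts are expressed by finitely many identities between algebraic functions and by the non-vanishing of finitely many determinants. Put in $\mathcal Z$ the poles and branch points of these functions and the zeros of these determinants. The facts then hold at every $z\in\Omega$, with uniform constants by compactness. ∎

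From now on $\Omega$ is fixed. Constants $C,c>0$ may depend on $P$, on $\Omega$ and on the constants in the assumptions. For $v\in\mathbb C^D\otimes\mathbb C^N$ we write $v(i)\in\mathbb C^D$ for its value at the site $i$.

### 3.3 A priori bounds

For a square matrix $M$, let $\ell_k^+(M)$ be the sum of $\log^+$ of its $k$ largest singular values, and let $\ell^-(M)=\sum_i\log^-\sigma_i(M)$.

The function $\operatorname{Tr}|\cdot|^\gamma$ is subadditive, so $\operatorname{Tr}|L(z)|^\gamma\le C(n+\Theta(A))$. Concavity of the logarithm gives
$$\ell_k^+(L(z))\le Ck\log\Big(2+\frac{n+\Theta(A)}k\Big). \tag{3.1}$$
Next, $\ell^-(L)=\ell^+_{Dn}(L)-\log|\det L|$. By Lemma 3.1(i), $-\log|\det L(z)|\le Cn+\sum_i\log^-|z-\lambda_i|$, where the $\lambda_i$ are the eigenvalues of $P(A)$. Therefore
$$\|\ell^-(L(\cdot))\|_{L^2(\Omega)}\le Cn\log\big(2+\Theta(A)/n\big). \tag{3.2}$$
Both bounds also hold for $L^\circ$. Finally, Hölder's inequality gives, for $z$ in a compact set,
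$$\operatorname{Tr}|P(A)-z|^{\gamma/\deg P}\le C(n+\Theta(A)). \tag{3.3}$$
So (3.1) and (3.2) hold for $P(A)-z$ on every compact set.

## 4 The delocalization of approximate kernels

This section involves no randomness. Let $0<\delta<1$, let $1\le k\le\delta^4N$, and put $\tau=\delta N/k$.

A site $i$ is *active* for a subspace $V\subset\mathbb C^D\otimes\mathbb C^N$ if $|v(i)|\ge e^{-2\tau}$ for some unit vector $v\in V$. A point $z\in\Omega$ is *$(\delta,k)$-regular* if every subspace of dimension at least $k$, on which $L(z)$ or $L(z)^T$ has norm at most $e^{-\tau}$, has at least $\delta^2N$ active sites.

**Theorem 4.1 (Delocalization for most spectral parameters).** *There is $\delta_0>0$ such that, if $\delta\le\delta_0$ and $A$ is any tuple of size $N$ with $\Theta(A)\le N/\delta$, the set of points of $\Omega$ which are not $(\delta,k)$-regular has area at most $2\delta$.*

Approximate null vectors at many different points $z_j$ must be linearly dependent. We show that such a dependence is almost zero at every site used by few of the vectors. This shrinks their common support, and iteration makes the support empty.

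*Proof.* We use only that $L^\circ$ is rational in $z$ and satisfies (3.2) for every tuple. Both properties survive transposition. It is thus enough to show that the points where the condition fails for $L$ have area at most $\delta$. Call these points bad, and suppose their area exceeds $\delta$.

Put
$$\rho=\log(1/\delta),\qquad m=\lceil\delta^{3/2}N/k\rceil .$$
Since $\delta\ge(k/N)^{1/4}$, we have $(N/k)^{5/8}\le m\le2\sqrt\delta\,\tau$. In particular, fixed powers of $N/k$ are bounded by $e^{Cm}$. Let $g$ be a common denominator of the $b_c^\circ$ with zeros in $\mathcal Z$, and let $q$ bound the degree of $g(z)L^\circ(z)$ in $z$.

*Step 1: Preparation.* Let $J_0$ be an index set whose size is the least power of $2$ above $6(q+1)DN/k$. Choose greedily bad points $z_j$, $j\in J_0$, at mutual distances at least $r=(\delta/(\pi|J_0|))^{1/2}$.

Each $z_j$ comes with a subspace whose set $S_j$ of active sites satisfies $|S_j|<\delta^2N$. On this subspace, restriction to $S_j^c$ has squared Hilbert–Schmidt norm at most $DNe^{-4\tau}$. So it has norm at most $(2DN/k)^{1/2}e^{-2\tau}\le e^{-\tau}$ on a subspace of dimension at least $k/2$. Applying $T(z_j)^{-1}\otimes I$, we obtain subspaces $V_j$ on which
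$$\|L^\circ(z_j)v\|+\|v1_{S_j^c}\|\le Ce^{-\tau}\|v\|. \tag{4.1}$$

The $A_c$ have in total at most $\delta^3k$ singular values above $(N/k)^{2/\gamma}$. Replace these singular values by zero. Keep in $V_j$ the vectors whose $D$ components are orthogonal to the corresponding right singular vectors. Then (4.1) still holds, $\Theta(A)$ has not increased, $\|A_c\|\le e^{Cm}$, and $\dim V_j\ge k/3$.

*Step 2: Interpolation.* Fix a closed unit disc $\Omega'$, disjoint from $\mathcal Z$ and at distance at least $1$ from $\Omega$. Let $\zeta_1,\dots,\zeta_m\in\Omega'$ be at mutual distances at least $(2m)^{-1/2}$. We claim that if $I\subset J_0$, $|I|\le m$ and $f(\zeta)=\sum_{j\in I}x_j/(\zeta-z_j)$, then
$$\max_{j\in I}|x_j|\le e^{C\rho m}\max_{a\le m}|f(\zeta_a)|. \tag{4.2}$$

In an $r'$-separated planar set, the $n$-th nearest neighbour of a point is at distance at least $cr'\sqrt n$. Since $cδ^{5/2}\le r^2m\le1$, this gives
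$$\prod_{a'\ne a}|\zeta_a-\zeta_{a'}|\ge c^m,\qquad \prod_{j'\in I\setminus\{j\}}|z_j-z_{j'}|\ge(cr\sqrt m)^m\ge e^{-C\rho m}.$$
The polynomial $Q(\zeta)=f(\zeta)\prod_{j\in I}(\zeta-z_j)$ has degree less than $m$. Lagrange interpolation at the $\zeta_a$ gives $|Q(z_j)|\le C^m\max_a|f(\zeta_a)|$. As $Q(z_j)=x_j\prod_{j'\ne j}(z_j-z_{j'})$, (4.2) follows.

*Step 3: Shrinking the common support.* Suppose we are given $J\subset J_0$, a set $S$ of at least $\delta^2N$ sites, a number $\epsilon\ge e^{-\tau}$, and subspaces $V_j'\subset V_j$, $j\in J$, on which $\|v1_{S^c}\|\le\epsilon\|v\|$. Let $S'$ be the set of sites which belong to more than $m$ of the sets $S_j$, $j\in J$. We claim that there are subspaces $V_j''\subset V_j'$, of total codimension at most $(q+1)D|S|$, on which
$$\|v1_{S'^c}\|\le e^{C\rho m}\epsilon\|v\|. \tag{4.3}$$

Let $L_S^\circ$ be the pencil of the principal submatrices indexed by $S$. For these, $\Theta\le\delta^{-3}|S|$. By (3.2) on $\Omega'$, we have $\ell^-(L^\circ_S(\zeta))\le C\rho|S|$ on at least half of $\Omega'$. Choose there points $\zeta_1,\dots,\zeta_m$ separated as in Step 2. Each $L_S^\circ(\zeta_a)$ has at most $|S|/m$ singular values below $e^{-C\rho m}$.

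For $\mathbf v=(v_j)\in\bigoplus_{j\in J}V_j'$, put
$$w(\zeta)=\sum_{j\in J}\frac{v_j1_S}{\zeta-z_j}.$$
Impose the following conditions on $\mathbf v$:

- $\sum_jz_j^{\,n}v_j1_S=0$ for $0\le n<q$;
- each $w(\zeta_a)$ is orthogonal to the right singular vectors of $L_S^\circ(\zeta_a)$ with singular value below $e^{-C\rho m}$.

These are at most $(q+1)D|S|$ linear conditions.

The difference quotient of $gL_S^\circ$ between $\zeta$ and $z_j$ is a polynomial of degree less than $q$ in $z_j$. Hence the first conditions give
$$g(\zeta)L_S^\circ(\zeta)w(\zeta)=\sum_{j\in J}\frac{g(z_j)L_S^\circ(z_j)(v_j1_S)}{\zeta-z_j}.$$
By (4.1), $\|L_S^\circ(z_j)(v_j1_S)\|\le(Ce^{-\tau}+\epsilon\|L^\circ(z_j)\|)\|v_j\|\le e^{Cm}\epsilon\|v_j\|$. The second conditions then give $\|w(\zeta_a)\|\le e^{C\rho m}\epsilon\|\mathbf v\|$ for every $a$.

This bound persists if $v_j1_S$ is replaced by $v_j1_{S_j}$ in the definition of $w$, because the two vectors differ by at most $C\epsilon\|v_j\|$. After this replacement, each coordinate of $w$ at a site outside $S'$ has at most $m$ poles. Apply (4.2) to each such coordinate, sum the squares, and use (4.1) outside $S_j$. We get
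$$\sum_{j\in J}\|v_j1_{S'^c}\|^2\le(e^{C\rho m}\epsilon)^2\|\mathbf v\|^2$$
on a subspace of codimension at most $(q+1)D|S|$.

The quadratic form on the left is block diagonal in $j$. Let $V_j''$ be the spectral subspace of its $j$-th block for the eigenvalues at most $(e^{C\rho m}\epsilon)^2$. The min-max principle gives the claim.

*Step 4: Iteration.* Start with $J=J_0$, $S=[N]$ and $\epsilon=e^{-\tau}$, and apply Step 3. If $|J|\le m$, stop. Otherwise keep the half of $J$ with the largest dimensions $\dim V_j''$. Replace $S$ by $S'$, enlarged if necessary to $\lceil\delta^2N\rceil$ sites, replace $\epsilon$ by $e^{C\rho m}\epsilon$, and repeat. There are at most $C\rho$ rounds.

The first round lowers the average dimension of the subspaces by at most $k/6$. Since $|S'|\le|J|\delta^2N/m$, each later round lowers it by at most $C\delta^2N/m\le C\sqrt\delta\,k$. For small $\delta$, some subspace is therefore nonzero after the last round.

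In that round $S'$ is empty. So (4.3) gives
$$1\le\exp(C\rho^2m-\tau)\le\exp\big((2C\rho^2\sqrt\delta-1)\tau\big),$$
which is false for small $\delta$. ∎

## 5 Proof of Theorem 2.2

For an $n\times n$ matrix $M$, put $\Pi_k(M)=\prod_{i>k}\sigma_i(M)$, so that $\Pi_0(M)=|\det M|$. By a *minor of order $r$* we mean a function $\varphi(M)=\det(y_a^*Mx_b)_{a,b\le r}$, where $(x_a)$ and $(y_a)$ are orthonormal families. Then $\Pi_k(M)$ is the largest value of $|\varphi(M)|$ over the minors of order $n-k$.

### 5.1 The effect of one path

Let $A$ be a symmetric tuple of size $N$. A site is *isolated* if its rows and columns vanish in all the $A_c$. Let $u=c_1\cdots c_l\in\mathcal U$. Let $m_0=i,m_1,\dots,m_{l-1},m_l=j$ be distinct sites, with $m_1,\dots,m_{l-1}$ isolated. We denote by $L[w]$ the pencil obtained by inserting the entries
$$A_{c_h}(m_{h-1},m_h)=A_{\bar c_h}(m_h,m_{h-1})=w_h,\qquad h=1,\dots,l.$$
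Put $k_0=8D^2$.

**Lemma 5.1 (A path eliminates a small singular value).** *Let $\delta\le\delta_0$ and $k\le\delta^4N$, with $k=1$ or $k\ge k_0$. Put $k'=\lceil k/(4D)\rceil$ and $\tau=\delta N/k'$. Suppose that $z$ is $(\delta,k')$-regular, that $L=L(z)$ is invertible, and that $\sigma_k(L)\le e^{-4\tau}$.*

*Then there are a word $u\in\mathcal U$ and at least $c\delta^4N^2$ pairs $(i,j)$ of distinct non-isolated sites with the following property. For some minor $\varphi$ of order $DN-k+1$, the coefficient of $w_1\cdots w_l$ in $\varphi(L[w])$ has modulus at least $ce^{-5\tau}\Pi_k(L)$.*

*Proof.* Write $L=\sum_a\sigma_ay_ax_a^*$, with singular vectors respecting the decomposition of Lemma 3.1(ii). We use minors whose two families contain the $y_a$ and the $x_a$ with $a>k$. The pencil $L$ is the identity on isolated sites and $\sigma_k<1$. So both spans contain all vectors supported on $m_1,\dots,m_{l-1}$.

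Take the Schur complement with respect to these sites and expand in walks along the path, modulo $w_1^2,\dots,w_l^2$. Only the two walks which cross the path once survive. Hence the coefficient of $w_1\cdots w_l$ is
$$\frac d{d\xi}\Big|_{\xi=0}\varphi(L-\xi\Gamma),\qquad\Gamma=b_u\otimes E_{ij}+b_{\bar u}\otimes E_{ji}, \tag{5.1}$$
where the $E_{ij}$ are matrix units. As $\mathcal U$ is finite, it suffices to find for each pair a word that works.

*The case $k\ge k_0$.* One summand carries at least $k/D$ of the $k$ smallest singular values, and the $b_c$ do not all vanish on it. Split these singular values into two halves. Let $V_L$ be spanned by the $y_a$ of one half and $V_R$ by the $x_a$ of the other. Both spaces have dimension at least $k'+D$.

For unit vectors $y\in V_L$ and $x\in V_R$, use the families $(y,y_{k+1},\dots)$ and $(x,x_{k+1},\dots)$. In these families $L$ has matrix $\operatorname{diag}(0,\sigma_{k+1},\dots)$. So (5.1) equals $-\Pi_k(L)\,y^*\Gamma x$.

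By regularity, there are $\delta^2N$ sites $i$ for which $y$ can be chosen with $|y(i)|\ge e^{-2\tau}$. For each of them, apply regularity to $\{x\in V_R:x(i)=0\}$. This gives $\delta^2N$ sites $j$ for which $x$ can be chosen with $x(i)=0$ and $|x(j)|\ge e^{-2\tau}$. Then
$$y^*\Gamma x=y(i)^*b_ux(j).$$
By Lemma 3.1(ii), this has modulus at least $ce^{-4\tau}$ for some $u\in\mathcal U$. The sites $i,j$ are distinct. They are not isolated, since $x$ and $y$ vanish on isolated sites.

*The case $k=1$.* Take $\varphi=\det$. Put $H=L^{-1}$, with $D\times D$ blocks $H_{ij}$. We have $\|H\|\ge e^{4\tau}$, and some column of $H$ has norm at least $(DN)^{-1/2}\|H\|\ge e^{-\tau}\|H\|$.

The pencil $L$ maps this column to a unit vector. By regularity, there are $\delta^2N$ sites $j$ which carry a row of $H$ of norm at least $e^{-3\tau}\|H\|$. The pencil $L^T$ maps each such row to a unit vector. Using regularity again, each of these $j$ has $\delta^2N$ sites $i$ with $\|H_{ji}\|\ge e^{-5\tau}\|H\|$. Discard $i=j$. The remaining pairs are not isolated, because $H_{ji}\ne0$.

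Since $A$ is symmetric, $L\oplus L^T=I-\sum_c\hat b_c\otimes A_c$. By the Cayley–Hamilton theorem, the off-diagonal block $h=H_{ji}\oplus H_{ij}^T$ of its inverse lies in the span of the $\hat b_u$, $u\neq\emptyset$. Now (5.1) equals
$$-\det L\cdot\operatorname{Tr}(\Gamma H)=-\det L\cdot\operatorname{Tr}(\hat b_uh).$$
Lemma 3.1(iii) and the identity $|\det L|\,\|H\|=\Pi_1(L)$ conclude. ∎

### 5.2 Finding paths in the random matrices

We need a standard inequality of Remez type.

**Lemma 5.2.** *Let $f$ be a polynomial in $n$ independent variables and their conjugates, of degree at most $q$ in each variable. Suppose that their laws belong to a fixed finite set of diffuse measures. For any nonzero coefficient $a$ of $f$, one has $\mathbb E\log^-|f/a|\le C_qn$.*

*Proof.* For one real variable, write $f(y)=a_0\prod_i(y-\zeta_i)$. Every coefficient is bounded by $2^q|a_0|\prod_i\max(1,|\zeta_i|)$. Moreover, $\mathbb E\log^-\big(|y-\zeta|/\max(1,|\zeta|)\big)$ is bounded uniformly in $\zeta\in\mathbb C$. This proves the claim in this case.

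A complex diffuse law is dominated by a multiple of the uniform law on a square, so we can apply the real case twice. The general case follows by induction, using $\log^-|ab|\le\log^-|a|+\log^-|b|$. ∎

We generate the matrices as follows. For each letter $c$, each site $m\in W$ emits a Poisson$(\kappa/4)$ number of numbered *$c$-arrows*, with independent uniform targets in $[N]$. A $c$-arrow from $m$ to $m'\ne m$ *marks* the free entry on which $X_c(m,m')$ depends.

Free entries are then marked independently, each with probability at most $\kappa/N$. By Assumption 2, we may draw the marked entries of $X_j$ from $\pi_j$, and the unmarked outer entries from what remains of their laws.

Fix a large integer $s$. Constants that depend on $s$ are written $C_s$ or $c_s$. **The constants $C$ and $c$ do not depend on $s$.**

A site is *rich* if it emits exactly $2s+1$ arrows of each letter. A *connector* for $u=c_1\cdots c_l$ is a sequence of distinct rich sites $m_1,\dots,m_{l-1}$ such that the first $c_{h+1}$-arrow of $m_h$ points to $m_{h+1}$ for $1\le h\le l-2$. It has $s$ *terminal pairs* $(i_a,j_a)$, $a=1,\dots,s$:

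- $i_a$ is the target of the $\bar c_1$-arrow number $1+a$ of $m_1$;
- $j_a$ is the target of the $c_l$-arrow number $1+s+a$ of $m_{l-1}$.

A *bundle* consists of disjoint connectors, one for each $u\in\mathcal U$. Thus a bundle offers $s$ paths for each word, while its number of sites does not depend on $s$.

With probability tending to one, there are at most $CN$ arrows and at least $c_sN$ rich sites. To look for a connector, start from an unused rich site and follow first arrows, stopping if a target is not an unused rich site. As long as half of the rich sites are unused, each attempt succeeds with conditional probability at least $(c_s/2)^l$, and uses at most $l$ rich sites. This gives a positive proportion of disjoint bundles, with probability tending to one. For $C_s$ large, at most half of them contain a site receiving more than $C_s$ first arrows. Discard those.

We obtain $\varepsilon_s>0$ and an event of probability tending to one on which there are at most $CN$ arrows and at least $\varepsilon_sN$ such bundles. The event and the numbered bundles depend only on the numbers of arrows and on the targets of the first arrows. We condition on this event until the end of Step 2 in Section 5.4. For large $N$, this at most doubles the constant in Assumption 1.

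For $t\le\varepsilon_sN$, let $X^{(t)}$ be the tuple obtained by setting to zero the rows and columns of the first $t$ bundles. Let $L^{(t)}$ be its pencil. Note that $\Theta(X^{(t)})\le\Theta(X^{(0)})$. We use two properties.

**(a)** The terminal pairs of the first $t$ bundles are independent, uniform in $[N]^2$, and independent of $X^{(t)}$. Indeed, their arrows were not used to choose the bundles, and they mark only entries that have been set to zero.

**(b)** Let $1\le\omega\le t$, and condition on all the arrows and on $X^{(t)}$. A minor $\varphi(L^{(t-\omega)}(z))$ is a polynomial in the restored entries. Let $a$ be its constant term, or the coefficient of a monomial in marked entries. Then
$$\mathbb E\big[\log|\varphi(L^{(t-\omega)}(z))|\ \big|\ \text{arrows},X^{(t)}\big]\ge\log|a|-R, \tag{5.2}$$
where $R$ depends only on the arrows and $\mathbb ER\le C_s\omega$.

To prove (b), note that the polynomial has degree at most $2D$ in the entries at any given site. Set the unmarked restored entries to zero, one site at a time. At each site, their conditional law is at most $(1-\kappa/N)^{-2pN}\le C$ times their original law. So Assumption 3 bounds the cost of this step by $C$. Then apply Lemma 5.2 to the marked entries. This gives (5.2), with $R$ equal to $C$ times the total number of restored sites and restored marked entries. Each site of a bundle carries at most $C_s$ marked entries on average.

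### 5.3 Three inequalities

Define
$$\Phi(k,t)=\frac1N\,\mathbb E\int_\Omega\log\Pi_k(L^{(t)}(z))\,dz .$$
This function is **concave in $k$**, because singular values are increasing. By (3.1), (3.2) and Assumption 1, $|\Phi|\le C$.

**Proposition 5.3.** *Let $1\le\omega\le t\le\varepsilon_sN$. There is an integer $C_1$, independent of $s$, such that for all $k\geq0$ for which the terms are defined,*
$$\Phi(k,t-\omega)\ge\Phi(k,t)-C_s\frac\omega N, \tag{5.3}$$
$$\Phi(k+C_1t,t)\ge\Phi(k,0)-C\frac tN\log\Big(2+\frac Nt\Big). \tag{5.4}$$
*If $k=1$ or $k\ge k_0$, and $s\omega k\le N$, then*
$$\Phi(k-1,t-\omega)\ge\Phi(k,t)-\frac{C}{k\,(s\omega)^{1/10}}-C_s\frac\omega N. \tag{5.5}$$

*Proof.* For (5.3), apply (5.2) to the constant term of a minor which attains $\Pi_k(L^{(t)})$.

The difference $L^{(t)}-L^{(0)}$ has rank at most $r=C_1t$. By interlacing,
$$\log\Pi_{k+r}(L^{(t)})\ge\log\Pi_k(L^{(0)})-\ell_r^+(L^{(0)}).$$
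Together with (3.1) and Jensen's inequality, this gives (5.4).

For (5.5), put $\delta=(s\omega)^{-1/5}$. Then $k\le\delta^4N$, and $\delta\le\delta_0$ since $s$ is large. Let $k'$ and $\tau$ be as in Lemma 5.1, so that $\tau\le4D\delta N/k$. In the product of $\Omega$ with the probability space, let $\mathcal G$ be the set where:

- $z$ is $(\delta,k')$-regular for $X^{(t)}$, and $L^{(t)}(z)$ is invertible;
- either $\sigma_k(L^{(t)}(z))>e^{-4\tau}$, or one of the pairs given by Lemma 5.1 is a terminal pair of a restored connector for the word given by that lemma.

By Markov's inequality, $\Theta(X^{(t)})\le N/\delta$ with probability at least $1-C\delta$. Theorem 4.1 and property (a) therefore bound the measure of $\mathcal G^c$ by
$$C\delta+C(1-c\delta^4)^{s\omega}\le C\delta .$$

On $\mathcal G$, some minor of order $DN-k+1$ has a coefficient $a$ as in (b) with $|a|\ge ce^{-5\tau}\Pi_k(L^{(t)})$. In the first alternative this is a constant term, since $\Pi_{k-1}=\sigma_k\Pi_k$. In the second it is the coefficient from Lemma 5.1, since all the entries of the path are marked and restored.

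On $\mathcal G^c$, use a constant term together with the bound $\log\sigma_k\ge-\ell^-(L^{(t)})/k$. By (3.2) and the Cauchy–Schwarz inequality, the integral of $\ell^-(L^{(t)})$ over $\mathcal G^c$ is at most $C\sqrt\delta N$. Integrating (5.2) gives (5.5). ∎

### 5.4 Conclusion

*Step 1: From $K$ omitted singular values to none.* Let $K\to\infty$ with $N$, subject to $8K\le\varepsilon_sN$ and $2sK\le N$. We claim that
$$\Phi(0,4K)\ge\Phi(K,8K)-Cs^{-1/10}-C_s\frac KN-o(1). \tag{5.6}$$

Start at $(k,t)=(K,8K)$. Apply (5.5) for $k=K,\dots,k_0+1$, with $\omega_k=\lceil\sqrt{K/k}\rceil$. This uses at most $3K$ bundles, and
$$\sum_{k\le K}\frac1{k(s\omega_k)^{1/10}}\le s^{-1/10}\sum_{k\le K}\frac{(k/K)^{1/20}}k\le Cs^{-1/10}.$$
With (5.3), we obtain $\Phi(k_0,t)\ge\Phi_*$ for all $t\le5K$, where $\Phi_*=\Phi(K,8K)-Cs^{-1/10}-C_sK/N$.

Now apply (5.5) with $k=1$ and $\omega=\lceil\sqrt K\rceil$. By concavity, for $\omega\le t\le5K$,
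$$\Phi(0,t-\omega)\ge\Phi(1,t)-o(1)\ge\Big(1-\frac1{k_0}\Big)\Phi(0,t)+\frac{\Phi_*}{k_0}-o(1).$$
Iterate this $\lfloor\sqrt K/2\rfloor$ times from $t=5K$. This uses at most $K$ bundles and brings $\Phi(0,\cdot)$ above $\Phi_*-o(1)$. One more use of (5.3) proves (5.6).

*Step 2: Contraction.* Fix an integer $h$, and then $\varepsilon>0$ small in terms of $h$ and $s$. Put $K_0=\lfloor\varepsilon N\rfloor$, $K_a=2^aK_0$, and
$$d_a=\big(\Phi(K_0,0)-\Phi(0,4K_a)\big)^+,\qquad0\le a\le h.$$
By concavity,
$$\Phi(K_a,8K_a)\ge(1-\theta)\Phi(0,8K_a)+\theta\,\Phi(K_0+8C_1K_a,8K_a),$$
where $\theta=K_a/(K_0+8C_1K_a)\ge\theta_0:=1/(1+8C_1)$. Combining this with (5.4) and (5.6), we get
$$d_a\le(1-\theta_0)d_{a+1}+Cs^{-1/10}+e .$$
Here $e\to0$ when $N\to\infty$ and then $\varepsilon\to0$, for fixed $h$ and $s$. Since $d_h\le C$, iteration and (5.3) give
$$\limsup_{\varepsilon\to0}\limsup_{N\to\infty}\big(\Phi(K_0,0)-\Phi(0,0)\big)\le C(1-\theta_0)^h+Cs^{-1/10}. \tag{5.7}$$

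Call random matrices $M_N(z)$ *tame* if
$$\lim_{\varepsilon\to0}\limsup_{N\to\infty}\frac1N\,\mathbb E\int_\Omega\ell^+_{\lfloor\varepsilon N\rfloor}(M_N(z))\,dz=0 .$$
As in (3.1), the $X_c$ and $L=L^{(0)}$ are tame. Moreover,
$$\ell^+_{K_0}(L^{-1})\le\log\Pi_{K_0}(L)-\log\Pi_0(L)+\ell_{K_0}^+(L).$$
The conditioning of Section 5.2 can be removed by (3.2) and the Cauchy–Schwarz inequality. Letting $h,s\to\infty$ in (5.7), we conclude that $L^{-1}$ is tame.

*Step 3: Return to the polynomial.* By Weyl's inequalities, both $\ell_k^+(M+M')$ and $\ell_k^+(MM')$ are at most $2\ell_k^+(M)+2\ell^+_k(M')+k$. Thus sums, products and blocks of tame matrices are tame. By Lemma 3.1(i), the inverse of $M=P(\mathbf X_N)-z$ is tame.

For $\eta<1$, distinguishing whether or not $\sigma_k(M)\ge\eta$ gives
$$\sum_i\log^+\frac\eta{\sigma_i(M)}\le\ell_k^+(M^{-1})+\frac{\ell^-(M)^2}{k\log(1/\eta)} .$$
Take $k=\lfloor\varepsilon N\rfloor$ and use (3.2) for $M$. Letting $N\to\infty$, then $\eta\to0$, then $\varepsilon\to0$ proves (2.1) on $\Omega$.

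Finitely many discs disjoint from $\mathcal Z$ cover $\mathcal K$ up to a set of arbitrarily small area. That set contributes little, again by (3.2). This proves (2.1).

*Step 4: Hermitization.* Suppose that the $\nu_z$ exist. Put
$$U_N(z)=\frac1N\log|\det(P(\mathbf X_N)-z)|,\qquad U_{N,\eta}(z)=\int\log\max(t,\eta)\,d\nu_{N,z}(t),$$
and define $U_\eta$ from $\nu_z$ in the same way. By (3.3), $\mathbb E\int_{\mathcal K}|U_{N,\eta}-U_\eta|\to0$ for each $\eta$.

As $\eta\downarrow0$, the functions $U_\eta$ decrease to $U$. Their integrals are bounded below by (3.2), so they converge in $L^1(\mathcal K)$. Since $U_{N,\eta}-U_N$ is the integrand of (2.1), we obtain $\mathbb E\int_{\mathcal K}|U_N-U|\to0$.

Taking Laplacians, $\mathcal L_{P(\mathbf X_N)}\to\mu_P$ in probability against smooth compactly supported functions. Weyl's inequality between eigenvalues and singular values, together with (3.3), bounds $\mathbb E\int|\lambda|^{\gamma/\deg P}d\mathcal L_{P(\mathbf X_N)}$. This gives tightness, so $\mu_P$ is a probability measure and the convergence is weak. ∎

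## 6 Proofs of Theorem 2.1 and Corollary 2.3

### 6.1 Proof of Theorem 2.1

The measures $\nu_z$ exist by Proposition A.1. It remains to check the three assumptions. Assumption 3 can be checked one matrix at a time, by setting the rows of the matrices to zero successively.

*Growth.* Take $\gamma\le1$ smaller than all stability indices and at most all moment exponents. By subadditivity, $\operatorname{Tr}|X|^\gamma$ is at most the sum of the $\gamma$-th powers of the Euclidean norms of the rows. For a row $(x_i)$, this power is at most
$$1+\sum_i|x_i|^21_{|x_i|\le1}+\sum_i|x_i|^\gamma1_{|x_i|>1}.$$
Its expectation is bounded in both models.

*Stable matrices.* The density of $y$ is positive and asymptotic to a positive multiple of $|x|^{-\alpha-\dim_{\mathbb R}\mathbb K}$ at infinity [3]. So the density of an entry is at least $c/N$ on $\{1\le|x|\le2\}$. This is Assumption 2.

For Assumption 3, choose an **irrational** $\beta\in(\alpha,2)$. Comparing characteristic functions shows that $y$ has the law of $ay'$, where $y'$ is isotropic $\beta$-stable and $a^\beta$ is an independent positive $(\alpha/\beta)$-stable variable. Condition on the factors $a$ and absorb all scales into $f$. We may then assume that the variables of $f$ form a vector $\mathbf y$ of independent $\beta$-stable variables.

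Let $\mathbf y_1,\mathbf y_2$ be independent copies of $\mathbf y$. For every $t\in(0,1)$, the vector $t^{1/\beta}\mathbf y_1+(1-t)^{1/\beta}\mathbf y_2$ has the law of $\mathbf y$. For fixed $\mathbf y_1,\mathbf y_2$, the value of $f$ at this vector is
$$F(t)=\sum_{i+j\le q}f_{ij}\,t^{i/\beta}(1-t)^{j/\beta},\qquad f_{00}=1.$$

The functions in this sum are linearly independent. Indeed, after grouping by $i$, the nonzero groups vanish at $t=0$ to orders in $i/\beta+\mathbb Z$, and these orders are distinct.

Consider coefficient vectors of norm one. The corresponding functions are holomorphic and uniformly bounded on the disc $|t-\frac12|\le\frac25$. By compactness, their suprema on $[\frac14,\frac34]$ are bounded below. Jensen's formula bounds their number of zeros in $|t-\frac12|\le\frac13$. Dividing out these zeros and applying Harnack's inequality gives
$$\int_{1/4}^{3/4}\log^-|F(t)|\,dt\le C_q.$$
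The same bound follows for coefficient vectors of norm at least one. Averaging over $\mathbf y_1,\mathbf y_2$ proves Assumption 3, for any choice of $W$.

*Networks.* The law of $w$ dominates $\theta\pi$, for some $\theta>0$ and some diffuse $\pi$ invariant under conjugation. So each off-diagonal free entry is of one of three kinds: *smooth*, with probability $\theta d/N$ and law $\pi$; *rough*, with probability $(1-\theta)d/N$; or empty.

The number of sites with no rough entry in any of the networks has mean at least $cN$ and variance $O(N)$. Condition on the event, of probability tending to one, that there are at least $cN/2$ of them. Relabel the sites so that a fixed set $W$ of this size consists of such sites. Relabelling changes no eigenvalue or singular value.

Given the positions of the rough entries, the outer free entries are independent. In a network, each off-diagonal one is smooth with a probability of order $1/N$, and is zero otherwise. Their joint law does not depend on the positions of the rough entries. Hence they are independent of the blocks indexed by $W^c$, and Assumption 2 holds. Lemma 5.2 gives Assumption 3, since a site carries a bounded mean number of smooth entries.

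Theorem 2.2 applies, and the conditioning is removed by (3.1) and (3.2). ∎

### 6.2 Proof of Corollary 2.3

For $\varepsilon>0$, the matrices of $\mathbf X_N^\varepsilon$ are non-singular networks. Let $U^\varepsilon$ be the associated potentials. The potential $U^0$ exists by Proposition A.1, and is locally integrable as in Step 4 of Section 5.4.

The perturbation has mean rank $O(\varepsilon N)$, so $\nu_z^\varepsilon\to\nu_z^0$ as $\varepsilon\to0$. With (3.3), this gives $\limsup_{\varepsilon\to0}U^\varepsilon(z)\le U^0(z)$.

For the lower bound, note that one entry affects $P(\mathbf X_N^\varepsilon)$ by a matrix of bounded rank and bounded degree. So every minor has bounded degree in each added entry. By Lemma 5.2 and Markov's inequality, with probability at least $1/2$,
$$\log\Pi_k(P(\mathbf X^\varepsilon_N)-z)\ge\log\Pi_k(P(\mathbf X_N)-z)-C\varepsilon N .$$
Take $k=\lfloor\theta N\rfloor$, let $N\to\infty$ and then $\theta\to0$. This gives $U^\varepsilon(z)\ge U^0(z)-C\varepsilon$.

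By dominated convergence, $U^\varepsilon\to U^0$ locally in $L^1$. The Brown measures have a uniformly bounded moment, so they converge weakly to $\mu_P$. Theorem 2.1 and a diagonal argument conclude. ∎

## Appendix A. On the convergence of singular values

This appendix adapts the moment computation of [13, 14] to our models.

**Proposition A.1.** *Let $\mathbf X_N$ consist of independent stable Lévy matrices and networks with arbitrary weights. For all $P$ and $z$, the measure $\nu_{N,z}$ converges weakly in probability to a deterministic probability measure.*

*Proof.* Changing each matrix by rank at most $r$ moves the distribution function of $\nu_{N,z}$ by at most $Cr/N$. Group the free entries according to their larger index. The bounded differences inequality then shows that it suffices to prove the convergence of $\mathbb E\nu_{N,z}$. By the same rank bound, it suffices to do so after modifications whose mean rank is an arbitrarily small fraction of $N$.

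First delete the entries of modulus larger than a constant. For an off-diagonal entry $x$ and $a+b\ge1$, the quantity $N\,\mathbb E[x^a\bar x^b]$ now converges and is bounded by $C^{a+b}$. In the stable case with $a+b=1$, it vanishes by symmetry. Moments of diagonal entries are $O(1/N)$.

Expand the mean normalized trace of a word of length $n$ in closed walks. A pattern with $v$ sites and $e$ distinct free entries contributes $O(N^{v-1-e})$, and $e\ge v-1$. Only trees survive, and their contributions converge. There are at most $n^n$ patterns, so all mean $*$-moments converge, with limits bounded by $(Cn)^n$.

Write each matrix as $H+iH'$ with $H,H'$ Hermitian. Each of these Hermitian matrices has a limiting spectral law with an exponential moment. Polynomials are dense in every $L^q$, $q<\infty$, of such a law. By Hölder's inequality, the mean joint moments therefore still converge after applying the function $f(x)=\max(-R,\min(x,R))$ to all these matrices.

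The resulting matrices are uniformly bounded, so their joint moments determine the limit of $\mathbb E\nu_{N,z}$. Finally, the mean rank of $f(H)-H$ is an arbitrarily small fraction of $N$ when $R$ is large. ∎
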